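\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}

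\title[Terminal semistable reduction]{Terminal semistable reduction holds up to stable birational equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over an excellent discrete valuation ring of any residue characteristic, every projective family with geometrically integral generic fiber becomes, after a finite base change, stably birational to a dlt family with reduced special fiber and $\QQ$-factorial terminal total space. Without base change, every integral projective scheme over an excellent Dedekind domain, for instance over $\ZZ$, is stably birational to one with $\QQ$-factorial terminal singularities.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A degeneration of algebraic varieties is usually studied on a model with mild singularities. In residue characteristic zero, two theorems supply such models. Resolution of singularities \cite{Hir} makes the total space regular. Semistable reduction \cite{KKMS} makes, after a finite base change, the special fiber a reduced divisor with simple normal crossings. The minimal model program works with weaker conditions: the total space should be $\QQ$-factorial and terminal, and should form a divisorially log terminal (dlt) pair with the special fiber. In positive residue characteristic, even this weaker existence question is open.

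\begin{problem}\label{prob}
Do terminal models, and dlt reductions after a finite base change, exist in every dimension and every residue characteristic?
\end{problem}

We solve the stable birational form of this problem. That is, we allow the function field to be enlarged by independent variables, and by nothing else apart from the base change. We write $k(X)$ for the function field of an integral scheme $X$.

\begin{thm}\label{thm:reduction}
Let $R$ be an excellent discrete valuation ring with fraction field $F$, let $X$ be a flat projective $R$-scheme with geometrically integral generic fiber, and let $c\ge2$ be an integer. There are a finite extension $F'/F$, a discrete valuation ring $R'$ of $F'$ dominating $R$, a normal integral scheme $W$ and a projective surjective morphism $W\to X_{R'}$ with the following properties.
\begin{enumerate}
\item The extension $k(W)/k(X_{R'})$ is purely transcendental.
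\item The scheme $W$ is $\QQ$-factorial and terminal, and $K_W$ is Cartier.
\item The special fiber $W_0$ is reduced, and the pair $(W,W_0)$ is dlt.
\item Outside a closed subset of codimension at least $c$, the scheme $W$ is regular and $W_0$ has simple normal crossings.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:model}
Let $R$ be an excellent Dedekind domain or a field, let $X$ be an integral quasi-projective $R$-scheme, let $Z\subsetneq X$ be a closed subset, and let $c\ge2$ be an integer. There are a normal integral scheme $W$ and a projective surjective morphism $f\colon W\to X$ with the following properties.
\begin{enumerate}
\item The extension $k(W)/k(X)$ is purely transcendental.
\item The scheme $W$ is $\QQ$-factorial and terminal, and $K_W$ is Cartier.
\item The set $f^{-1}(Z)$ is the support of a reduced divisor $\Delta_W$, and $(W,\Delta_W)$ is dlt.
\item Outside a closed subset of codimension at least $c$, the scheme $W$ is regular and $\Delta_W$ has simple normal crossings.
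\end{enumerate}
\end{thm}

For example, every projective variety over $\QQ$ is stably birational to the generic fiber of a projective $\ZZ$-scheme which is terminal at all primes.

In arbitrary residue characteristic, semistable reduction is known for curves \cite{DM}, and resolution is known in dimension at most three \cite{CP}. In all dimensions, the closest results are de Jong's theorems on alterations \cite{dJ96,dJ97}, with the refinements of Gabber \cite{ILO} and Temkin \cite{Tem}. They give regular schemes, but they replace $k(X)$ by a finite extension, which in general changes the stable birational class. Macaulayfication \cite{Kaw,Ces} keeps the function field, but gives no control of discrepancies.

Perry and Schreieder \cite{PS} have recently sketched a proof of resolution over perfect fields whose characteristic is large relative to the dimension. They also report an anonymous formal proof in every positive characteristic; see \cite{Hu,Tian} for other announcements. We use none of these. Resolution over a field would supersede Theorem~\ref{thm:model} over that field, so the main interest of that theorem is in mixed characteristic. Theorem~\ref{thm:reduction} is not known to follow from resolution even in equal characteristic $p$, because the argument of \cite{KKMS} fails at components whose multiplicity is divisible by $p$.

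\begin{rem}
We do not solve the birational form of Problem~\ref{prob}. The number of variables that we add depends on $c$ and on the degree of an alteration. We also do not assert that $W$ is Cohen--Macaulay, that $W_0$ satisfies Serre's condition $S_2$, or that the generic fiber of $W$ is smooth.
\end{rem}

Both proofs start from a regular alteration $Y\to X$ on which a finite group $G$ acts, with $k(Y)^G$ purely inseparable over $k(X)$. One can return to $k(X)$ by taking the quotient by $G$ and then quotients by derivations, but wild quotients need not be log canonical. Before each quotient, we therefore pass to a smooth fibration $P\to Y$ with rational fibers. For the resulting quotient $P\to W$, the log discrepancies satisfy
\begin{equation}\label{eq:intro}
e\,A_W(u)\ \ge\ A_P(v)-v(\theta).
\end{equation}
Here $u$ is a divisorial valuation over $W$, and $v$ is an extension of $u$ with ramification index $e$. The error term $v(\theta)$ is the exponent of the different, or its inseparable analogue. It can be bounded in terms of any one function that generates the field extension. On the other hand, every fiber coordinate adds its own order of vanishing to $A_P(v)$. If the fibers carry many independent generators, the error term is absorbed. In the Galois case these generators are permuted coordinates, and in the inseparable case they are translated coordinates.

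Several earlier results lie behind this estimate. Yasuda \cite{Yas25} proved that quotients of affine space by permutations of coordinates are canonical over any field, by comparing discriminant exponents with dimensions of spaces of wild covers. The Galois case of Proposition~\ref{prop:key} is a relative counterpart of his theorem. It needs many more variables, but it allows an arbitrary action on the base and works in mixed characteristic. Discrepancies of linear quotients by $\ZZ/p\ZZ$ and by $\alpha_p$ are studied in \cite{Yas19,PRY}. Adding representations in order to raise the codimension of fixed loci is the device of Godeaux and Serre \cite{Ser58}, and the fact that this only adds variables to the field of invariants is the classical no-name lemma. The canonical divisor formula for quotients by derivations goes back to Rudakov and Shafarevich \cite{RS}.

Section~\ref{sec:prelim} reviews discrepancies, finite covers and alterations. Section~\ref{sec:estimates} constructs $P$ and $W$ for a single quotient and estimates the discrepancies of $W$. Section~\ref{sec:proofs} deduces the two theorems.

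From now on, $R$ is an excellent Dedekind domain or a field, and a \emph{variety} is an integral quasi-projective $R$-scheme. Morphisms and group actions are over $R$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Singularities of pairs}

We follow \cite[Chapters 1 and 2]{Kol}. Let $X$ be a normal variety with function field $M$. The generic stalk $\omega_M$ of its canonical sheaf over $R$ is a one-dimensional $M$-vector space which does not depend on the birational model. A nonzero $\eta\in\omega_M$ defines a canonical divisor $\dv(\eta)$ on every normal model.

A \emph{divisorial valuation over $X$} is a valuation $v=\ord_E$, where $E$ is a prime divisor on a normal variety $X'$ with a projective birational morphism to $X$. We write $v(\eta)$ for the coefficient of $E$ in $\dv(\eta)$. If $K_X=\dv(\eta)$ and $K_X+\Delta$ is $\QQ$-Cartier, the \emph{log discrepancy} is
\[
A_{X,\Delta}(v)=1+v(\eta)-v(K_X+\Delta).
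\]
It does not depend on $\eta$. We put $A_X=A_{X,0}$, and $A_{X,\Delta}(av)=aA_{X,\Delta}(v)$ for integers $a\ge0$. In particular, the trivial valuation has log discrepancy $0$.

The variety $X$ is \emph{terminal} if $A_X(\ord_E)>1$ for every exceptional $E$. For a reduced divisor $\Delta$, the pair $(X,\Delta)$ is \emph{snc} if $X$ is regular and $\Delta$ has simple normal crossings. It is \emph{dlt} if it is snc outside a closed subset $T$, and $A_{X,\Delta}(v)>0$ for every divisorial valuation with center in $T$. Regular varieties are terminal, and snc pairs have nonnegative log discrepancies \cite[Section 2.1]{Kol}.

\begin{defn}\label{def:mild}
Let $c\ge2$ be an integer. A pair $(X,\Delta)$ with $\Delta$ reduced is \emph{$c$-mild} if $X$ is normal and $\QQ$-factorial, $K_X$ is Cartier, and there is a closed subset $T\subset X$ of codimension at least $c$ such that
\begin{enumerate}
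\item $(X,\Delta)$ is snc outside $T$;
\item $A_{X,\Delta}(v)\ge c$ for every divisorial valuation $v$ with center in $T$.
\end{enumerate}
\end{defn}

A $c$-mild pair is dlt. Its underlying variety is terminal, since $A_X\ge A_{X,\Delta}\ge2$ over $T$. An snc pair is $c$-mild for every $c$, with $T=\emptyset$.

\begin{lem}\label{lem:variables}
Let $Y$ be a normal variety with $K_Y$ Cartier and function field $L$. Let $v$ be a divisorial valuation over $Y\times\AA^N$, and let $z_1,\dots,z_N$ be the coordinates of $\AA^N$. Then $v|_L$ is trivial or a positive integer multiple of a divisorial valuation over $Y$, and
\[
A_{Y\times\AA^N}(v)\ \ge\ A_Y(v|_L)+\sum_{i=1}^N v(z_i).
\]
\end{lem}

\begin{proof}
Let $H$ be the sum of the coordinate hyperplanes. If $v|_L$ is trivial, the center of $v$ lies over the generic point of $Y$. There $(Y\times\AA^N,H)$ is snc, which gives the inequality.

Suppose $v|_L=aw$, where $a\ge1$ and $w$ has value group $\ZZ$. Let $z$ and $y$ be the centers of $v$ and $w$. Recall that
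\[
\trdeg(\kappa(w)/\kappa(y))\le\dim\cO_{Y,y}-1,
\]
with equality if and only if $w$ is divisorial (see \cite[Lemma 2.22]{Kol}). As $v$ is divisorial,
\[
\trdeg(\kappa(v)/\kappa(y))=\dim\cO_{z}-1+\trdeg(\kappa(z)/\kappa(y))=\dim\cO_{Y,y}+N-1.
\]
Since $\trdeg(\kappa(v)/\kappa(w))\le N$, the valuation $w$ is divisorial.

Write $w=\ord_E$ with $E$ on $\mu\colon Y'\to Y$. Shrink $Y'$ around the generic point of $E$ so that $(Y',E)$ is snc and $K_{Y'}-\mu^*K_Y=(A_Y(w)-1)E$. Then $v$ has a center on $Y'\times\AA^N$, where $E\times\AA^N+H$ has simple normal crossings. Hence
\[
A_{Y\times\AA^N}(v)=A_{Y'\times\AA^N}(v)+a(A_Y(w)-1)\ge\sum_iv(z_i)+aA_Y(w).\qedhere
\]
\end{proof}

\subsection{Finite covers}

Let $\rho\colon P\to W$ be a finite surjective morphism of normal varieties, with function field extension $L/M$. Finite duality gives $\rho_*\omega_P=\mathcal{H}om(\rho_*\cO_P,\omega_W)$, so
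\[
\omega_L=\Hom_M(L,M)\otimes_M\omega_M.
\]
This identification is compatible with adjoining a variable $t$. Namely, $\theta\otimes(\eta\wedge dt)=\pm(\theta\otimes\eta)\wedge dt$, where $\theta$ is extended $M(t)$-linearly and $dt$ is the relative differential.

Let $u$ be a divisorial valuation over $W$. An \emph{extension} of $u$ is a divisorial valuation $v$ over $P$ with $v|_M=eu$, where $1\le e\le[L:M]$. Extensions are obtained by normalizing in $L$ a model on which $u$ is a divisor. If $B$ is the integral closure of $\cO_u$ in $L$, then $\Hom_{\cO_u}(B,\cO_u)$ is a free $B$-module of rank one. Given $0\ne\theta\in\Hom_M(L,M)$, write $\theta$ as $b$ times a generator, with $b\in L$, and put $v(\theta)=v(b)$. By duality,
\begin{equation}\label{eq:duality}
v(\theta\otimes\eta)=v(\theta)+e\,u(\eta).
\end{equation}

\begin{lem}\label{lem:compare}
Suppose that $K_W$ is Cartier and that $\ord_E(\theta)=0$ for every prime divisor $E$ on $P$. Then \eqref{eq:intro} holds for every divisorial valuation $u$ over $W$ and every extension $v$.
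\end{lem}

\begin{proof}
Take $K_W=\dv(\eta)$ and $K_P=\dv(\theta\otimes\eta)$. By \eqref{eq:duality} we have $K_P=\rho^*K_W$, and then $A_P(v)-1=v(\theta)+e(A_W(u)-1)$. Now use $e\ge1$.
\end{proof}

The next two lemmas bound $v(\theta)$. They make no assumption on the extension of residue fields.

\begin{lem}\label{lem:galois}
Suppose that $L/M$ is Galois. Let $I$ be a subgroup of the Galois group containing the inertia group of $v$. Let $\zeta\in L$ be such that the elements $\sigma\zeta$, $\sigma\in I$, are distinct and lie in $\cO_v$. Then
\[
0\le v(\Tr)\le\sum_{\sigma\in I\setminus\{1\}}v(\zeta-\sigma\zeta).
\]
\end{lem}

\begin{proof}
All terms of the sum are nonnegative, so we may assume that $I$ is the inertia group. The number $v(\Tr)$ is the exponent of the different. The extension $L^I/M$ is unramified at $v$, so it does not contribute. The element $\zeta$ generates $L/L^I$ and has minimal polynomial $\varphi(T)=\prod_{\sigma\in I}(T-\sigma\zeta)$. Finally, $\varphi'(\zeta)$ belongs to the different; see \cite[Sections I.7 and III.6]{Ser79}.
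\end{proof}

\begin{lem}\label{lem:insep}
Suppose that $L/M$ is purely inseparable of degree $p$. Let $\partial$ be a nonzero $M$-derivation of $L$ with $\partial^p=0$, and put $\theta=\partial^{p-1}\in\Hom_M(L,M)$.
\begin{enumerate}
\item If $\zeta\in\cO_v$ and $\partial\zeta\ne0$, then $v(\theta)\le(p-1)\,v(\partial\zeta)$.
\item Let $A\subset L$ be a subring with $\partial A\subset A$, and suppose $\partial\zeta=1$ for some $\zeta\in A$. Then $A$ is free over $A_0=A\cap M$, and $\theta$ generates the $A$-module $\Hom_{A_0}(A,A_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
In both cases $1,\zeta,\dots,\zeta^{p-1}$ is a basis of $L/M$. Let $\lambda\colon L\to M$ take the coefficient of $\zeta^{p-1}$. The functional $\theta$ kills the image of $\partial$, so $\theta(\zeta^i\partial\zeta)=0$ for $0\le i\le p-2$. Put $a=\partial\zeta/\zeta$. The operator $\partial+a$ is conjugate to $\partial$, so Jacobson's formula gives
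\[
0=(\partial+a)^p=a^p+\partial^{p-1}(a).
\]
Multiplying by $\zeta^p$, we get $\theta(\zeta^{p-1}\partial\zeta)=-(\partial\zeta)^p$. Therefore
\begin{equation}\label{eq:theta}
\theta=-(\partial\zeta)^{p-1}\lambda
\end{equation}
in the $L$-vector space $\Hom_M(L,M)$.

(1) We have
\[
\Hom_{\cO_u}(\cO_v,\cO_u)\subset\Hom_{\cO_u}(\cO_u[\zeta],\cO_u)=\cO_u[\zeta]\,\lambda\subset\cO_v\lambda.
\]
Thus $v(\lambda)\le0$, and \eqref{eq:theta} gives the bound.

(2) Let $b=\sum_{i\le r}b_i\zeta^i\in A$, with $r<p$ and $b_i\in M$. Then $r!\,b_r=\partial^rb\in A$. By descending induction all $b_i$ lie in $A_0$. So $A=A_0[\zeta]$ is free, and its dual is generated by $\lambda=-\theta$.
\end{proof}

We call $\rho$ an \emph{elementary cover} if $L/M$ is Galois of degree at least two, or purely inseparable of degree $p$. Put $d=[L:M]$ and $G=\Aut(L/M)$, so that $G$ is trivial in the second case. We use the following standard facts.

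First, let $P$ be a normal variety, and let $M\subset k(P)$ be an $R$-subfield of one of these two types. In the Galois case, assume that $G$ acts on $P$. Then there is an elementary cover $P\to W$ with $k(W)=M$. In the Galois case $W=P/G$. In the inseparable case $W$ is the topological space of $P$ with the sheaf $\cO_P\cap M$. It is of finite type by the Artin--Tate lemma, and quasi-projective because the norm of an ample line bundle is ample. Any projective surjective morphism $P\to X$ with $k(X)\subset M$ factors through a projective morphism $W\to X$.

Second, the fibers of an elementary cover are the $G$-orbits. If $H$ is a Cartier divisor on $P$, then $\rho_*H$ is Cartier, being locally defined by a norm. If $H$ is also $G$-invariant, then $\rho^*\rho_*H=dH$. Since $\rho_*\rho^*=d$ on Weil divisors, $\rho^*$ is injective, and $W$ is $\QQ$-factorial whenever $P$ is.

\subsection{Galois alterations}

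A \emph{Galois alteration} is a projective, surjective and generically finite morphism of varieties $\phi\colon Y\to X$ such that $k(Y)/k(X)$ is a normal extension and $G=\Aut(k(Y)/k(X))$ acts on $Y$. A reduced divisor on $Y$ is \emph{$G$-strict} if it is $G$-invariant and distinct components in the same orbit are disjoint. Nodal curves are assumed to have geometrically connected fibers.

\begin{thm}[{de Jong \cite[Theorems 5.9, 5.13 and Corollary 5.15]{dJ97}}]\label{thm:dJ}\leavevmode
\begin{enumerate}
\item Let $X$ be a variety and $Z\subsetneq X$ a closed subset. There is a Galois alteration $\phi\colon Y\to X$ such that $Y$ is regular and $\phi^{-1}(Z)$ is contained in a $G$-strict divisor with simple normal crossings.
\item Let $R$ and $X$ be as in Theorem~\ref{thm:reduction}. There are a discrete valuation ring $R_1$ of a finite extension of $F$ which dominates $R$, a Galois alteration $Y_n\to X_{R_1}$, a tower of projective nodal curves
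\[
Y_n\to Y_{n-1}\to\dots\to Y_0=\Spec R_1,
\]
and closed subsets $Z_i\subset Y_i$ as follows. The set $Z_0$ is the closed point. The curve $Y_i\to Y_{i-1}$ is smooth outside $Z_{i-1}$. The set $Z_i$ is the union of the preimage of $Z_{i-1}$ and of disjoint sections in the smooth locus. The set $Z_n$ is $G$-invariant.
\end{enumerate}
\end{thm}

For the projectivity in (1), see also \cite{KW}. In de Jong's form of (2), the group also acts on a finite cover of $\Spec R$. To get the form above, normalize that cover, pass to the subgroup acting trivially on it, and localize at a closed point.

We combine (2) with the toroidal method of \cite{KKMS}. The argument is standard, and we give it in order to keep track of the group.

\begin{prop}\label{prop:semistable}
Let $R$ and $X$ be as in Theorem~\ref{thm:reduction}. There are a discrete valuation ring $R'$ of a finite extension of $F$ which dominates $R$, and a Galois alteration $Y\to X_{R'}$, such that $Y$ is regular and its special fiber is a reduced $G$-strict divisor with simple normal crossings.
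\end{prop}

\begin{proof}
Take the tower of Theorem~\ref{thm:dJ}(2). A pointed nodal curve over a log regular pair, smooth outside the boundary, is log smooth over that pair and log regular \cite[Expos\'e VI, 1.9]{ILO}. Hence $(Y_n,Z_n)$ is log smooth over $(\Spec R_1,Z_0)$.

A log regular pair has a sequence of log blow-ups, compatible with all its automorphisms, which makes the scheme regular and the boundary a normal crossings divisor \cite[Expos\'e VIII, Sections 3.3--3.4]{ILO}; see also \cite{Niz}. Apply it to $(Y_n,Z_n)$, and then take the barycentric subdivision. We obtain a $G$-equivariant projective modification $Y'$ which is regular and log smooth over $R_1$, and whose boundary is $G$-strict with simple normal crossings.

Group the boundary components into $G$-orbits. This gives regular $G$-invariant divisors $D_1,\dots,D_{r+l}$, numbered so that the special fiber is $\sum_{i=1}^rm_iD_i$ with $m_i>0$. For a positive integer $\nu$, consider the cone
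\[
\Sigma_\nu=\Bigl\{(a_1,\dots,a_r,b)\in\RR_{\ge0}^{r+1}\Bigm|\nu b=\sum_im_ia_i\Bigr\},
\]
with the lattice of integer points in its span. Some positive integer multiple of any lattice polytope has a projective unimodular triangulation \cite[Chapter III, Theorem 4.1]{KKMS}. So, for a suitable $\nu$ divisible by all $m_i$, the cone $\Sigma_\nu$ has a projective subdivision into unimodular cones whose primitive generators all satisfy $b=1$.

Let $\varpi$ be a uniformizer of $R_1$, and put $R'=R_1[\varpi^{1/\nu}]$. Let $Y''$ be the base change of $Y'$ to $R'$ in the category of fine saturated log schemes. It is log smooth over $R'$, hence log regular and normal \cite[Theorems 8.2 and 4.1]{Kato}. It is therefore the normalization of $Y'_{R'}$, which is integral because the generic fiber of $Y'$ is geometrically integral.

The $D_i$ and $\varpi^{1/\nu}$ define a $G$-invariant map from the cone complex of $Y''$ to $\Sigma_\nu\times\RR_{\ge0}^l$. This map identifies each cone, with its lattice, with a face of the target. Pulling back the subdivision of $\Sigma_\nu$ gives a $G$-equivariant projective log blow-up $Y\to Y''$. Its cones are unimodular, so $Y$ is regular and its boundary has simple normal crossings. The condition $b=1$ says that the special fiber is reduced. Two components in one $G$-orbit map to the same ray of the subdivision, so they do not meet. Finally, $k(Y)^G$ is purely inseparable over $k(X_{R'})$, so $Y\to X_{R'}$ is a Galois alteration with group $G$.
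\end{proof}

\section{Elementary covers and discrepancy estimates}\label{sec:estimates}

In this section, $\pi\colon Y\to X$ is an elementary cover of degree $d$, with function field extension $L/M$ and group $G$. We assume that $K_Y$ is Cartier. We fix a reduced $G$-invariant divisor $\Delta$ on $Y$ and an integer $m\ge4d$.

\subsection{The construction}

We first define a smooth projective morphism $Q\to Y$, a subfield $M_1\subset k(Q)$, a closed subset $\Gamma_Q\subset Q$, functionals $\theta_0$ and $\theta$, and a canonical divisor $K_Q$.

\subsubsection*{The Galois case}
Let $Q=Y\times(\PP^1)^{md}$, with affine coordinates $x_{j,\tau}$ for $1\le j\le m$ and $\tau\in G$. Extend the action of $G$ by $\sigma(x_{j,\tau})=x_{j,\sigma\tau}$, and put $M_1=k(Q)^G$. If $\beta_1,\dots,\beta_d$ is a basis of $L/M$, the elements
\[
t_{j,i}=\sum_{\tau\in G}\tau(\beta_i)\,x_{j,\tau}
\]
are invariant, and the matrix $(\tau(\beta_i))$ is invertible. Hence $k(Q)=L(t_{j,i})$, and $M_1=M(t_{j,i})$ is purely transcendental over $M$.

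For $z\in Q$, consider the subgroup
\[
I_z=\{\sigma\in G\mid x_{j,\sigma\tau}(z)=x_{j,\tau}(z)\text{ in }\PP^1(\kappa(z))\text{ for all }j,\tau\}.
\]
The set $\Gamma_Q=\{z\mid I_z\ne1\}$ is closed, $G$-invariant, and of codimension at least $m$. Put $\theta_0=\theta=\Tr$. Choose $0\ne\eta_1\in\omega_{M_1}$ and put $K_Q=\dv(\theta_0\otimes\eta_1)$. This divisor is Cartier because $Q\to Y$ is smooth, and it is $G$-invariant by \eqref{eq:duality}.

\subsubsection*{The inseparable case}
Here $d=p$. Write $L=M(x)$, let $D$ be the $M$-derivation with $Dx=1$, and put $\theta_0=D^{p-1}$. Choose $0\ne\eta\in\omega_M$ and put $K_Y=\dv(\theta_0\otimes\eta)$. The sections $h$ of $\cO_X$ with
\begin{equation}\label{eq:h}
hD(\cO_Y)\subset\cO_Y(-\Delta),\qquad hD(\cO_Y(-K_Y))\subset\cO_Y(-K_Y)
\end{equation}
form a nonzero coherent ideal, since $D$ is $\cO_X$-linear and $\pi$ is finite. As $X$ is quasi-projective, this ideal contains $\cO_X(-C)$ for an effective Cartier divisor $C$. Over an open subset $U\subset X$ on which $C$ has an equation $h$, put
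\[
\partial=hD,\qquad\theta=\partial^{p-1}=h^{p-1}\theta_0.
\]
Note that $\partial^p=0$. Statements involving $h$, $\partial$ or $\theta$ are understood locally over such open subsets.

Adjoin variables $t_1,\dots,t_m$ with $Dt_j=0$, and put $M_1=M(t_1,\dots,t_m)$. Over $U$, let $Q$ be $\pi^{-1}(U)\times(\PP^1)^m$ with the affine coordinates
\[
x_j=\frac{t_j+x}{h}.
\]
Changing $h$ multiplies the $x_j$ by a unit. So these pieces glue to a fiber product $Q$ of $m$ projective line bundles over $Y$. With $y_j=1/x_j$, we have
\begin{equation}\label{eq:partial}
\partial x_j=1,\qquad\partial y_j=-y_j^2.
\end{equation}
Thus $\partial$ preserves $\cO_Q$. Let $\Gamma_Q=\{y_1=\dots=y_m=0\}$, which has codimension $m$.

Put $\eta_1=\eta\wedge dt_1\wedge\dots\wedge dt_m$ and $K_Q=\dv(\theta_0\otimes\eta_1)$. Relative to $L$ we have $dt_j=h\,dx_j$. Consider the chart with coordinates $y_j$ for $j\in J$ and $x_j$ for $j\notin J$. If $q_Y$ is a local equation of $K_Y$, then $q=q_Yh^m\prod_{j\in J}y_j^{-2}$ is a local equation of $K_Q$. By \eqref{eq:h} and \eqref{eq:partial},
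\begin{equation}\label{eq:log}
\partial q/q=\partial q_Y/q_Y+2\sum_{j\in J}y_j\ \in\ \cO_Q.
\end{equation}

\subsubsection*{The varieties $P$ and $W$}
The rest of the construction is the same in both cases. Its purpose is to make $K_W$ Cartier. Take symbols $s_0,\dots,s_{d-1}$, fixed by $G$ or killed by $D$, and put
\[
P=\Proj_Q\Sym\bigl(\cO_Qs_0\oplus\dots\oplus\cO_Qs_{d-2}\oplus\cO_Q(-K_Q)s_{d-1}\bigr).
\]
If $q$ is a local equation of $K_Q$, then $s_0,\dots,s_{d-2},qs_{d-1}$ are homogeneous coordinates on the fibers. In the Galois case, $G$ acts on $P$ because $K_Q$ is invariant. In the inseparable case, $\partial$ preserves $\cO_P$ by \eqref{eq:log}. Let $\rho\colon P\to W$ be the elementary cover of degree $d$ with
\[
k(W)=M_1(s_1/s_0,\dots,s_{d-1}/s_0).
\]
This field is purely transcendental over $M$. We extend $\theta_0$ and $\theta$ to $k(W)$-linear functionals on $k(P)$. We have a commutative diagram of projective surjective morphisms
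\[
\xymatrix{P\ar[r]^{\rho}\ar[d]_{g}&W\ar[d]^{f}\\ Y\ar[r]_{\pi}&X\rlap{.}}
\]
Let $\Gamma\subset P$ be the preimage of $\Gamma_Q$.

For an open subset $V\subset Y$, every line bundle on $V\times\AA^n$ comes from $V$, since $V$ is normal. Hence, over each standard chart of $Q$, the variety $P$ is covered by charts $V\times\AA^N$ whose coordinates include those of the chart of $Q$.

\begin{lem}\label{lem:free}\leavevmode
\begin{enumerate}
\item The morphism $\rho$ is flat on $P\setminus\Gamma$.
\item Let $v$ be an extension of a divisorial valuation over $W$. If its center is not in $\Gamma$, then $v(\theta)\le0$. If its center is a prime divisor on $P$, then $v(\theta)=0$.
\item The ramification index of $\rho$ along every component of $g^*\Delta$ is $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Note that $\Gamma$ contains no divisor. In the Galois case, the inertia group of a point of $P$ over $z\in Q$ is contained in $I_z$. So $\rho$ is \'etale outside $\Gamma$, and all the assertions follow.

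In the inseparable case, some $x_j$ is regular at any given point outside $\Gamma$. Assertions (1) and (2) follow from Lemma~\ref{lem:insep} with $\zeta=x_j$. For (3), let $E$ be a component of $\Delta$, and let $a$ be a uniformizer of $\cO_{Y,E}$. Then $a$ is also a uniformizer along $g^{-1}(E)$, and $\partial a\in(a)$ by \eqref{eq:h}. Thus $\partial$ induces a derivation of the function field of $g^{-1}(E)$. This derivation is nonzero since $\partial x_j=1$, and it kills the function field of $\rho(g^{-1}(E))$. The residue degree is therefore $p$, and the ramification index is $1$.
\end{proof}

\subsection{The Gorenstein index of $W$}

\begin{lem}\label{lem:cartier}
The divisor $K_W$ is Cartier.
\end{lem}

\begin{proof}
Put $\eta_2=\eta_1\wedge d(s_1/s_0)\wedge\dots\wedge d(s_{d-1}/s_0)$ and $K_W=\dv(\eta_2)$. Locally on $Q$ we have $\theta_0\otimes\eta_1=q\,\xi$, where $\xi$ generates $\omega_Q$. With differentials relative to $Q$,
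\[
\theta_0\otimes\eta_2=\pm\,\xi\wedge d(s_1/s_0)\wedge\dots\wedge d(s_{d-2}/s_0)\wedge d(qs_{d-1}/s_0).
\]
The divisor of this form on $P$ is $-dH$, where $H=\{s_0=0\}$. Since $H$ is Cartier and $G$-invariant, $dH$ is the pullback of the Cartier divisor $\rho_*H$.

Now apply \eqref{eq:duality} and Lemma~\ref{lem:free}(2). In the Galois case they give $\rho^*K_W=-dH$. In the inseparable case $\theta_0=h^{1-p}\theta$, and they give
\[
\rho^*K_W=-dH+(p-1)\rho^*f^*C.
\]
In both cases $\rho^*K_W$ is the pullback of a Cartier divisor. The lemma follows because $\rho^*$ is injective on Weil divisors.
\end{proof}

\subsection{Discrepancies of $W$}

The following estimate is the key to both theorems.

\begin{prop}\label{prop:key}
Let $u$ be a divisorial valuation over $W$, and let $v$ be an extension with ramification index $e$. Then
\[
e\,A_W(u)\ \ge\ A_Y(v|_L)+\begin{cases}m/2&(\text{the center of $v$ lies in $\Gamma$}),\\0&(\text{otherwise}).\end{cases}
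\]
\end{prop}

\begin{proof}
The assertion is local on $X$. By Lemmas~\ref{lem:free}(2) and~\ref{lem:cartier}, Lemma~\ref{lem:compare} applies, so
\begin{equation}\label{eq:main}
e\,A_W(u)\ge A_P(v)-v(\theta).
\end{equation}
If the center of $v$ is not in $\Gamma$, then $v(\theta)\le0$, and $A_P(v)\ge A_Y(v|_L)$ by Lemma~\ref{lem:variables}. This proves the second inequality.

Suppose that the center lies in $\Gamma$. We claim that there are integers $b_1,\dots,b_m\ge1$ with
\begin{equation}\label{eq:claim}
A_P(v)\ge A_Y(v|_L)+\sum_{j=1}^mb_j,\qquad v(\theta)\le2d\,b_j\quad(1\le j\le m).
\end{equation}

\emph{The Galois case.} Let $z$ be the center of $v$ on $Q$, and put $I=I_z$. This group is nontrivial and contains the inertia group of $v$. Put $y_{j,\tau}=x_{j,\tau}$ if $x_{j,\tau}(z)\ne\infty$, and $y_{j,\tau}=1/x_{j,\tau}$ otherwise. These are the coordinates of a chart containing $z$. For $\sigma\in I$, we have $\sigma(y_{j,1})=y_{j,\sigma}$, and $y_{j,1}-y_{j,\sigma}$ vanishes at $z$. Put
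\[
b_j=\sum_{\sigma\in I\setminus\{1\}}v(y_{j,1}-y_{j,\sigma})\ \ge1.
\]
Lemma~\ref{lem:galois} with $\zeta=y_{j,1}$ gives $v(\theta)\le b_j$. Replacing $y_{j,\sigma}$ by $y_{j,1}-y_{j,\sigma}$, for all $j$ and all $\sigma\in I\setminus\{1\}$, is an invertible linear change of coordinates. So Lemma~\ref{lem:variables} gives the first inequality of \eqref{eq:claim}.

\emph{The inseparable case.} All $y_j$ vanish at the center of $v$. Put $b_j=v(y_j)\ge1$. Lemma~\ref{lem:variables} again gives the first inequality. By \eqref{eq:partial} and Lemma~\ref{lem:insep}(1) with $\zeta=y_j$, we have $v(\theta)\le2(p-1)b_j$.

This proves the claim. Averaging over $j$ and using $m\ge4d$, we get
\[
v(\theta)\le\frac{2d}{m}\sum_jb_j\le\frac12\sum_jb_j.
\]
Together with \eqref{eq:main} and \eqref{eq:claim}, this gives
\[
e\,A_W(u)\ge A_Y(v|_L)+\frac12\sum_jb_j\ge A_Y(v|_L)+\frac m2.\qedhere
\]
\end{proof}

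Let $\Delta_W$ be the reduced divisor on $W$ with support $\rho(g^{-1}(\Delta))$. Since $g^{-1}(\Delta)$ is $G$-invariant, Lemma~\ref{lem:free}(3) gives
\begin{equation}\label{eq:boundary}
\rho^*\Delta_W=g^*\Delta.
\end{equation}

\begin{cor}\label{cor:step}
Let $c\ge2$ and $m=2cd$. If $(Y,\Delta)$ is $cd$-mild and $\Delta$ is $G$-strict, then $(W,\Delta_W)$ is $c$-mild.
\end{cor}

\begin{proof}
The variety $P$ is covered by charts $V\times\AA^N$ with $V\subset Y$ open, so it is $\QQ$-factorial. Hence $W$ is $\QQ$-factorial. The divisor $K_W$ is Cartier by Lemma~\ref{lem:cartier}.

Let $T_Y\subset Y$ be as in Definition~\ref{def:mild}. Replacing it by the intersection of its translates, we may assume that it is $G$-invariant. Put
\[
T_P=g^{-1}(T_Y)\cup\Gamma,\qquad T=\rho(T_P).
\]
Then $\rho^{-1}(T)=T_P$, and $T$ has codimension at least $cd$.

Let $w\in W\setminus T$, and choose $z\in P$ over it. The pair $(P,g^*\Delta)$ is snc at $z$, and $\rho$ is flat at $z$. So $\cO_{W,w}$ is regular. Let $a_1,\dots,a_r$ be local equations of the components of $\Delta_W$ through $w$. By \eqref{eq:boundary}, the pullback of each of these components is the sum of one $G$-orbit of components of $g^*\Delta$. By strictness, exactly one member of this orbit passes through $z$. Thus $a_1,\dots,a_r$ are part of a regular system of parameters of $\cO_{P,z}$. They are linearly independent in $\mathfrak m_z/\mathfrak m_z^2$, hence also in $\mathfrak m_w/\mathfrak m_w^2$. So $(W,\Delta_W)$ is snc outside $T$.

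Let $u$ be a divisorial valuation with center in $T$, and let $v$ be an extension. Its center lies in $T_P$. By \eqref{eq:boundary} we have $e\,u(\Delta_W)=v(g^*\Delta)$. So Proposition~\ref{prop:key} remains true with $A_{W,\Delta_W}$ and $A_{Y,\Delta}$ in place of $A_W$ and $A_Y$. If the center of $v$ lies in $g^{-1}(T_Y)$, then $v|_L$ is nontrivial and $A_{Y,\Delta}(v|_L)\ge cd$. If it lies in $\Gamma$, we use $A_{Y,\Delta}(v|_L)\ge0$ and $m/2=cd$. In both cases $e\,A_{W,\Delta_W}(u)\ge cd$. Since $e\le d$, we get $A_{W,\Delta_W}(u)\ge c$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:reduction} and~\ref{thm:model}}\label{sec:proofs}

\subsection{Descent along a Galois alteration}

\begin{prop}\label{prop:descent}
Let $\phi\colon Y\to X$ be a Galois alteration with group $G$, let $\Delta$ be a $G$-strict divisor such that $(Y,\Delta)$ is snc, and let $c\ge2$. There are a $c$-mild pair $(W,\Delta_W)$ and a projective surjective morphism $f\colon W\to X$ such that $k(W)/k(X)$ is purely transcendental and the following hold.
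\begin{enumerate}
\item If $\Supp\Delta=\phi^{-1}(Z)$ for a closed subset $Z\subset X$, then $\Supp\Delta_W=f^{-1}(Z)$.
\item If $\Delta=\phi^*B$ for a Cartier divisor $B$ on $X$, then $\Delta_W=f^*B$.
\end{enumerate}
\end{prop}

\begin{proof}
The extension $k(Y)^G/k(X)$ is purely inseparable. So there is a tower
\[
k(X)=L_0\subset L_1\subset\dots\subset L_r=k(Y)
\]
whose steps are purely inseparable of degree $p$, except that the last step is $k(Y)^G\subset k(Y)$ if $G\ne1$. Put $c_i=c\,[L_i:L_0]$.

By descending induction on $i$, we construct a $c_i$-mild pair $(W_i,\Delta_i)$ and a projective surjective morphism $W_i\to X$ satisfying (1) and (2). We require that $k(W_i)=L_i(\mathbf t)$ as an extension of $k(X)$, for a finite set $\mathbf t$ of independent variables. For $i=r$, take $(Y,\Delta)$ with $\mathbf t$ empty.

Suppose that $(W_i,\Delta_i)$ is given and $i\ge1$. The subfield $L_{i-1}(\mathbf t)\subset L_i(\mathbf t)$ defines an elementary cover $W_i\to X_i$ of degree $[L_i:L_{i-1}]$, with $X_i$ projective over $X$. If this cover is Galois, then $i=r$, the group $G$ acts on $W_r=Y$, and $\Delta_r$ is $G$-strict. Otherwise the group of the cover is trivial, and strictness is automatic.

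Corollary~\ref{cor:step}, applied to this cover, gives a $c_{i-1}$-mild pair $(W_{i-1},\Delta_{i-1})$ which is projective and surjective over $X_i$. Its function field is purely transcendental over $L_{i-1}(\mathbf t)$. Properties (1) and (2) are inherited by \eqref{eq:boundary}, since $\rho$ is surjective and $\rho^*$ is injective. The pair $(W_0,\Delta_0)$ is as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:model}}

Replace $X$ by its blow-up along $Z$, and $Z$ by its preimage. Then $Z$ is the support of an effective Cartier divisor. Take $\phi\colon Y\to X$ as in Theorem~\ref{thm:dJ}(1). The reduced divisor $\Delta$ with support $\phi^{-1}(Z)$ is $G$-invariant and is contained in a $G$-strict divisor with simple normal crossings. Hence $\Delta$ is $G$-strict and $(Y,\Delta)$ is snc.

Proposition~\ref{prop:descent} gives a projective surjective morphism $f\colon W\to X$ with $k(W)/k(X)$ purely transcendental, and a $c$-mild pair $(W,\Delta_W)$ with $\Supp\Delta_W=f^{-1}(Z)$. The remaining assertions follow from Definition~\ref{def:mild} and the observations after it. \qed

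\subsection{Proof of Theorem~\ref{thm:reduction}}

Take $R'$ and $\phi\colon Y\to X_{R'}$ as in Proposition~\ref{prop:semistable}, and work over the excellent ring $R'$. Let $B$ be the special fiber of $X_{R'}$, regarded as a Cartier divisor. Then $\Delta=\phi^*B$ is reduced and $G$-strict, and $(Y,\Delta)$ is snc.

Proposition~\ref{prop:descent} gives a projective surjective morphism $f\colon W\to X_{R'}$ with $k(W)/k(X_{R'})$ purely transcendental, and a $c$-mild pair $(W,\Delta_W)$ with $\Delta_W=f^*B$. Thus the special fiber of $W$ is the reduced divisor $\Delta_W$. Assertions (2), (3) and (4) follow from Definition~\ref{def:mild} and the observations after it. \qed

\end{document}
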